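\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A Perspective on Determinant Maximization:\\ Sharp Thresholds for Information Gain and the Largest Simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic task in sensor placement, experimental design and Gaussian process optimization is to select $k$ measurements that maximize the information gain $\log\det(\I+\bm K_{S,S})$. The greedy method attains a $1-1/\ee$ fraction of the optimum, while known hardness results only exclude ratios extremely close to one. We show that the approximation threshold of this problem is an explicit constant $\alpha=0.786\ldots$. For every $\varepsilon>0$, rounding the matrix perspective relaxation of low-rank optimization yields a deterministic polynomial-time $(\alpha-\varepsilon)$-approximation, and an $(\alpha+\varepsilon)$-approximation is NP-hard. The same reduction shows that it is NP-hard to approximate the largest $k\times k$ principal minor of a positive semidefinite matrix within $\ee^{(1-\varepsilon)k}$, and the largest simplex in a $k$-dimensional polytope within $\ee^{(1/2-\varepsilon)k}$. Both exponents match Nikolov's algorithm.
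\end{abstract}

\section{Introduction}

Selecting a subset of vectors with a large determinant is a recurring problem in statistics, geometry and machine learning. Good approximation algorithms are available for its main variants. The known lower bounds, however, are far from their guarantees, so it has been unclear which of these algorithms can be improved. This paper answers the question under a cardinality constraint, both for the determinant and for its logarithm.

Our starting point is the maximum information gain problem:
\begin{align}\label{prob:main}
\OPT=\max_{S\subseteq[n]:\,|S|\le k}\ f(S),\qquad f(S):=\log\det(\I+\bm K_{S,S}),
\end{align}
where $\bm K$ is a rational $n\times n$ positive semidefinite matrix and $k\in[n]$. Up to a factor of two, $f(S)$ is the mutual information between a Gaussian signal with covariance $\bm K$ and noisy observations of its coordinates in $S$. Problem \eqref{prob:main} is also known as sensor selection \cite{shamaiah}, Bayesian D-optimal design, and monotone log-determinant maximization \cite{ohsaka}. Its value governs regret bounds in Gaussian process optimization \cite{srinivas}.

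A sum of $k$ rank-one matrices has rank at most $k$. Bertsimas, Cory-Wright and Pauphilet \cite{bcp} showed how to exploit such a constraint: represent the range by a projection matrix, take the matrix perspective of the objective, and relax the projection to its convex hull. We show that this technique leads to the best approximation ratio that any polynomial-time method can achieve for \eqref{prob:main}, unless $\mathrm P=\mathrm{NP}$.

\subsection{Motivating Example}
Two families of instances explain why the perspective is needed and where the threshold comes from. Let $\bm a_1,\dots,\bm a_n$ be the columns of $\bm K^{1/2}$, and write $\bm X(\bm z)=\sum_i z_i\bm a_i\bm a_i^\top$. If $\bm z$ is the indicator vector of $S$, then $f(S)=\log\det(\I+\bm X(\bm z))$.

\paragraph{Orthogonal Sensors:} Let $\bm K=a\I$, so that $\OPT=k\log(1+a)$. The usual Boolean relaxation, which lets $\bm z$ range over $[0,1]^n$ with $\sum_iz_i=k$, has value $n\log(1+ak/n)$. This tends to $ak$ as $n$ grows, so its gap is unbounded. The cause is that $\bm X(\bm z)$ spreads over far more than $k$ directions. The perspective relaxation charges for these directions and is exact on this instance.

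\paragraph{Random Sensors:} Now let $\bm K$ be $a$ times the Gram matrix of unit vectors in $\mathbb R^k$. An orthonormal basis has gain $k\log(1+a)$. By the Marchenko--Pastur law, $k$ independent random directions have gain $k(\phi(a)+o(1))$ \cite{verdu}, where
\begin{align}\label{eqn:phi}
\phi(a):=\min_{0<t\le1}\ \big\{\log(1+at)+c(t)\big\},\qquad c(t):=t-1-\log t\ \ge 0.
\end{align}
The worst ratio between the two is
\begin{align}\label{eqn:alpha}
\alpha:=\inf_{a>0}\ \frac{\phi(a)}{\log(1+a)}=0.786\ldots
\end{align}
We prove that, for large $k$, rounding never loses more than this ratio. Conversely, it is NP-hard to tell a family that contains an orthonormal basis from one in which no $k$ vectors do noticeably better than random directions.

\subsection{Literature Review}
Three lines of work bear on our results: (a) submodular maximization, (b) relax-and-round methods for determinants, and (c) hardness of approximation.

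Regarding (a), $f$ is monotone and submodular, so the greedy method has ratio $1-1/\ee$ \cite{nwf}. This is optimal for coverage functions \cite{feige}. Better ratios are known when the curvature or the spectrum is bounded \cite{svw}, but we are not aware of a better constant that holds for every $\bm K$.

Regarding (b), Nikolov \cite{nikolov} approximates the largest $k\times k$ principal minor within $\ee^{k+o(k)}$ and the largest $k$-simplex within $\ee^{k/2+o(k)}$, improving on \cite{khachiyan,disumma}. Singh and Xie \cite{singhxie} obtain the corresponding factor $\ee$ for D-optimal design. For Problem \eqref{prob:main}, such results give additive guarantees; see also \cite{fusion}. The relaxation we use appears in \cite[Section 4.4]{bcp}, where it is tested numerically and approximability is not studied. In eigenvalue form, it is an instance of Li's augmented factorization bound \cite{li}.

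Regarding (c), the largest minor and the largest simplex are NP-hard to approximate within $c^k$ for some constant $c>1$ \cite{koutis,civril,disumma}. The constants obtained are close to one. For Problem \eqref{prob:main}, Ohsaka \cite{ohsaka} proves hardness within a factor $1+10^{-10^{13}}$.

\subsection{Contributions and Structure}
We make two contributions. The first is a rounding scheme for the matrix perspective relaxation whose ratio tends to $\alpha$. The second is a deterministic reduction which proves that this ratio, and the guarantees of \cite{nikolov,singhxie}, cannot be improved. Table \ref{tab:summary} compares these results with the best earlier bounds known to us.

\begin{table}[h]
\centering\footnotesize
\caption{Fraction of the optimum that is achievable in polynomial time, or NP-hard to achieve.}\label{tab:summary}
\begin{tabular}{@{}llll@{}}\toprule
Problem & Known algorithm & Known hardness & This paper\\\midrule
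Information gain & $1-1/\ee$ \cite{nwf} & $(1+10^{-10^{13}})^{-1}$ \cite{ohsaka} & $\alpha-\varepsilon$ achievable, $\alpha+\varepsilon$ hard\\
Largest principal minor & $\ee^{-k-o(k)}$ \cite{nikolov} & $c^{-k}$, some $c>1$ \cite{civril,disumma} & $\ee^{-(1-\varepsilon)k}$ hard\\
Largest simplex & $\ee^{-k/2-o(k)}$ \cite{nikolov} & $c^{-k}$, some $c>1$ \cite{koutis,disumma} & $\ee^{-(1/2-\varepsilon)k}$ hard\\
D-optimal design & $\ee^{-1}$ \cite{singhxie} & $c^{-1}$, some $c>1$ \cite{disumma} & $\ee^{-1+\varepsilon}$ hard\\\bottomrule
\end{tabular}
\end{table}

Section \ref{sec:background} collects background. Section \ref{sec:round} analyzes the rounding scheme, and Section \ref{sec:hard} gives the reduction. Section \ref{sec:examples} derives the four thresholds in Table \ref{tab:summary}.

\paragraph{Notation:} Bold letters denote vectors and matrices, and logarithms are natural. We write $\bm A_{J,J'}$ for a submatrix and $\bm A_S$ for a set of columns; an empty determinant equals one. The spectral and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The orthogonal group is $O(r)$, and $(r)_j=r(r-1)\cdots(r-j+1)$.

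\section{Background on Determinants and Perspectives}\label{sec:background}
In this section, we recall some determinant inequalities and introduce the relaxation.

\subsection{Preliminaries}
Every square matrix satisfies $\det(\I+\bm A)=\sum_J\det\bm A_{J,J}$. For $\bm A,\bm B\succeq\bm 0$, we also have
\begin{align}
\det(\I+\bm A+\bm B)&\le\det(\I+\bm A)\det(\I+\bm B),\label{eqn:subadd}\\
\log\det(\I+\bm B)&\le q\log\big(1+\tr(\bm B)/q\big)\le\sqrt{q\tr(\bm B)}\qquad\text{if }\operatorname{rank}(\bm B)\le q.\label{eqn:rank}
\end{align}
The first holds because the left side equals $\det(\I+\bm A)\det(\I+\bm B^{1/2}(\I+\bm A)^{-1}\bm B^{1/2})$. The second follows from Jensen's inequality and $\log(1+x)\le\sqrt x$. Adding an index $i$ to $S$ increases $f$ by $\log(1+\bm a_i^\top(\I+\sum_{j\in S}\bm a_j\bm a_j^\top)^{-1}\bm a_i)$, so $f$ is monotone and submodular.

The value of the threshold is located by the following result (proof in Appendix \ref{app:alpha}):
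\begin{proposition}\label{prop:alpha}
We have
\[
\alpha=\inf_{0<t<1}\frac{t-1-2\log t}{\log(1-t+t^2)-2\log t}\qquad\text{and}\qquad 0.7861\le\alpha\le0.7863 .
\]
\end{proposition}

\subsection{The Matrix Perspective Relaxation}
For $\bm X\succeq\bm0$ and $\bm Y\succ\bm0$, the matrix perspective of $\log(1+x)$ is
\[
g(\bm X,\bm Y)=\bm Y^{1/2}\log\big(\I+\bm Y^{-1/2}\bm X\bm Y^{-1/2}\big)\bm Y^{1/2}.
\]
The perspective of a matrix concave function is jointly concave \cite[Theorem 2.2]{ebadian}. Following \cite{bcp}, we let $\bm Y$ range over the convex hull of the projections of rank at most $k$, and obtain the concave function
\[
\Gamma(\bm X):=\sup\big\{\tr g(\bm X,\bm Y):\ \bm0\prec\bm Y\preceq\I,\ \tr\bm Y\le k\big\}.
\]
The relaxation of Problem \eqref{prob:main} is then
\begin{align}\label{prob:relax}
\max_{\bm z\in[0,1]^n}\ \Gamma(\bm X(\bm z))\quad\text{s.t.}\quad\sum_iz_i=k.
\end{align}
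As in \cite{bcp}, one may take $\bm Y$ to commute with $\bm X$. We include a short proof.

\begin{lemma}\label{lem:eig}
Let $\bm X\succeq\bm0$ have eigenvalues $\lambda_1,\dots,\lambda_n$. Then
\[
\Gamma(\bm X)=\max\Big\{\sum_jy_j\log(1+\lambda_j/y_j):\ \bm y\in[0,1]^n,\ \sum_jy_j\le k\Big\},
\]
where a term with $y_j=0$ is zero. In particular, the value of \eqref{prob:relax} is at least $\OPT$.
\end{lemma}
\begin{proof}
Let $\bm x_1,\dots,\bm x_n$ be an orthonormal eigenbasis of $\bm X$. Given a feasible $\bm Y$, set $y_j=\bm x_j^\top\bm Y\bm x_j$ and $\bm u_j=\bm Y^{1/2}\bm x_j/\sqrt{y_j}$. Then $\bm y$ is feasible and each $\bm u_j$ is a unit vector. Jensen's inequality gives
\[
\bm x_j^\top g(\bm X,\bm Y)\bm x_j=y_j\,\bm u_j^\top\log\big(\I+\bm Y^{-1/2}\bm X\bm Y^{-1/2}\big)\bm u_j\le y_j\log(1+\lambda_j/y_j).
\]
Summing over $j$ proves one inequality. For the other, take $\bm Y=\sum_jy_j\bm x_j\bm x_j^\top$ with $\bm y>\bm0$ and use continuity in $\bm y$.

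By monotonicity, $\OPT$ is attained by a set $S$ of size $k$. For its indicator vector $\bm z$, the matrix $\bm X(\bm z)$ has at most $k$ nonzero eigenvalues. Letting $\bm y$ indicate them gives $\Gamma(\bm X(\bm z))\ge f(S)$.
\end{proof}

\section{Rounding the Matrix Perspective Relaxation}\label{sec:round}
In this section, we bound the relaxation by a one-parameter family of quantities. We then show that one member of the family is nearly attained by an integral solution.

\subsection{Lifting a Scalar Inequality}
By \eqref{eqn:phi} and \eqref{eqn:alpha},
\begin{align}\label{eqn:scalar}
\alpha\log(1+a)\le\log(1+at)+c(t)\qquad\forall a\ge0,\ t\in(0,1].
\end{align}
Applying this to each eigenvalue of $\bm X$ would cost $n\,c(t)$. The perspective reduces the cost to $k\,c(t)$:

\begin{proposition}\label{prop:lift}
For all $\bm X\succeq\bm0$ and $t\in(0,1]$, we have $\alpha\,\Gamma(\bm X)\le\log\det(\I+t\bm X)+k\,c(t)$.
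\end{proposition}
\begin{proof}
Let $\bm y$ be optimal in Lemma \ref{lem:eig}. If $y_j>0$, then \eqref{eqn:scalar} with $a=\lambda_j/y_j$ gives
\[
\alpha\,y_j\log(1+\lambda_j/y_j)\le y_j\log(1+t\lambda_j/y_j)+y_jc(t)\le\log(1+t\lambda_j)+y_jc(t).
\]
The last step uses concavity and $y_j\le1$. The resulting bound is trivial if $y_j=0$. Now sum over $j$.
\end{proof}

\subsection{The Rounding Scheme}
We keep each index $i$ independently with probability $tz_i$ and reweight the outcome by its determinant. This distribution is a form of proportional volume sampling \cite{nst,singhxie}, and is the regularized determinantal process of \cite{derezinski}. Reweighting favors larger sets, and we tune $t$ so that it restores the mean size to about $k$. The relative entropy of the reweighting then pays for the term $k\,c(t)$.

\begin{theorem}\label{thm:round}
Given a rational $\bm z\in[0,1]^n$ with $\sum_iz_i=k$, one can compute in deterministic polynomial time a set $S$ with $|S|\le k$ and
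\[
f(S)\ \ge\ \frac{\alpha}{1+2/\sqrt k}\ \Gamma(\bm X(\bm z)).
\]
\end{theorem}
\begin{proof}
Let $\bm C=\I+\bm K$. For $\bm p\in[0,1]^n$, let $\bm D=\Diag(\bm p)$, and let $R$ contain each index $i$ independently with probability $p_i$. Expanding in principal minors gives
\begin{align}\label{eqn:gen}
\E\big[\ee^{f(R)}x^{|R|}\big]=\det(\I-\bm D+x\bm D\bm C)=\det\big(\I-\bm D+x\bm D^{1/2}\bm C\bm D^{1/2}\big).
\end{align}
Take $\bm p=t\bm z$. At $x=1$, this equals $Z:=\det(\I+t\bm X(\bm z))$. Define two distributions on $\{0,\dots,n\}$, with the same support, by
\[
\mu_j=\Pr(|R|=j),\qquad\nu_j=\frac1Z\,\E\big[\ee^{f(R)}\,1\{|R|=j\}\big].
\]
The matrices $\I-\bm D$ and $\bm D^{1/2}\bm C\bm D^{1/2}$ are positive semidefinite and have a positive definite sum. Diagonalizing them simultaneously by a congruence gives $\sum_j\nu_jx^j=\prod_i(1-\theta_i+\theta_ix)$ with $\theta_i\in[0,1]$. Thus $\nu$ is the law of a sum of independent Bernoulli variables, and its variance is at most its mean $m(t)$. We proceed in four steps.

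\emph{Step 1: choosing $t$.} Let $\bm K_z=\Diag(\bm z)^{1/2}\bm K\Diag(\bm z)^{1/2}$ and $\bm C_z=\Diag(\bm z)+\bm K_z$. Differentiating \eqref{eqn:gen} gives
\[
m(t)=t\tr\big[(\I+t\bm K_z)^{-1}\bm C_z\big],\qquad m'(t)=\tr\big[(\I+t\bm K_z)^{-2}\bm C_z\big]\in[0,\tr\bm C].
\]
We have $m(0)=0$. We also have $m(1)\ge k$, because
\[
n-m(1)=\tr\big[(\I+\bm K_z)^{-1}(\I-\Diag(\bm z))\big]\le n-k .
\]
Hence bisection finds, in polynomial time, a rational $t\in(0,1]$ with $k\le m(t)\le k+1$. Fix this $t$.

\emph{Step 2: one set of each size.} For each $j$ with $\mu_j>0$, we have $\E[\ee^{f(R)}\mid|R|=j]=Z\nu_j/\mu_j$. By the method of conditional expectations, we find a set $S_j$ of size $j$ with
\begin{align}\label{eqn:Sj}
f(S_j)\ge\log Z+\log(\nu_j/\mu_j).
\end{align}
This takes polynomial time. Indeed, conditioning on the membership of some indices replaces the corresponding entries of $\bm p$ by $0$ or $1$. Each conditional expectation is therefore the ratio of the coefficients of $x^j$ in $\det(\I-\bm D+x\bm D\bm C)$ and $\det(\I-\bm D+x\bm D)$, for a rational $\bm D$.

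\emph{Step 3: the entropy bound.} By Jensen's inequality,
\[
\sum_j\nu_j\log\frac{\mu_jt^{-j}}{\nu_j}\le\log\E\big[t^{-|R|}\big]=\sum_i\log\big(1+(1-t)z_i\big)\le(1-t)k.
\]
Since $m(t)\ge k$, this gives $\sum_j\nu_j\log(\nu_j/\mu_j)\ge-m(t)\log t-(1-t)k\ge k\,c(t)$. Together with \eqref{eqn:Sj} and Proposition \ref{prop:lift}, we obtain
\begin{align}\label{eqn:avg}
\sum_j\nu_jf(S_j)\ge\log Z+k\,c(t)\ge\alpha\,\Gamma(\bm X(\bm z)).
\end{align}

\emph{Step 4: restoring feasibility.} For $j\le k$, let $S_j'=S_j$. For $j>k$, order $S_j$ arbitrarily, write $f(S_j)$ as a sum of $j$ marginal gains, and let $S_j'$ consist of the $k$ elements with the largest gains. By submodularity, $f(S_j')\ge(k/j)f(S_j)$. Output the best of the sets $S_j'$, and call it $S$. Then $f(S_j)\le(1+(j-k)_+/k)f(S)$ for every $j$. The variance bound yields
\[
\sum_j\nu_j(j-k)_+\le1+\tfrac12\sum_j\nu_j|j-m(t)|\le1+\tfrac12\sqrt{k+1}\le2\sqrt k .
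\]
So the left side of \eqref{eqn:avg} is at most $(1+2/\sqrt k)f(S)$.
\end{proof}

\begin{corollary}\label{cor:alg}
For every fixed $\varepsilon>0$, Problem \eqref{prob:main} has a deterministic polynomial-time $(\alpha-\varepsilon)$-approximation algorithm.
\end{corollary}
\begin{proof}
The cases $\bm K=\bm0$ and $k=n$ are trivial. If $k\le16/\varepsilon^2$, enumerate all feasible sets. Otherwise, note that the objective of \eqref{prob:relax} is concave. By Lemma \ref{lem:eig}, it is $(\max_iK_{ii})$-Lipschitz in the $\ell_1$ norm and can be evaluated to any number of bits in polynomial time. Since $\OPT\ge\log(1+\max_iK_{ii})$, the ellipsoid method \cite{gls} finds a feasible rational $\bm z$ with $\Gamma(\bm X(\bm z))\ge(1-\varepsilon/2)\OPT$ in polynomial time. Now apply Theorem \ref{thm:round}.
\end{proof}

\section{A Matching Hardness Result}\label{sec:hard}
In this section, we show that the second family in our motivating example is a computational barrier. Formally:

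\begin{theorem}\label{thm:hard}
Fix $a>0$, $\varepsilon>0$ and $k_0\in\mathbb N$. There is a deterministic polynomial-time map from 3SAT formulas to matrices $\bm V\in\mathbb Q^{k\times n}$ with unit columns and $k\ge k_0$, such that:
\begin{enumerate}
\item[(a)] If the formula is satisfiable, then some $k$ columns of $\bm V$ are orthonormal.
\item[(b)] Otherwise, $\log\det(\I+a\bm V_S^\top\bm V_S)\le k(\phi(a)+\varepsilon)$ for every $S\subseteq[n]$ with $|S|=k$.
\end{enumerate}
\end{theorem}

The reduction follows the pattern of Feige's reduction for coverage \cite{feige}, with orthonormal bases in place of partition systems. We first analyze it with random bases and then replace these by a fixed table.

We use two published results. A \emph{Label Cover} instance is a simple bipartite graph $(\mathcal U,\mathcal W,\mathcal E)$ with a map $\pi_{uw}:[L]\to[L]$ on each edge $uw$. A labeling $\sigma:\mathcal U\cup\mathcal W\to[L]$ satisfies $uw$ if $\pi_{uw}(\sigma(u))=\sigma(w)$. The value of the instance is the largest fraction of edges that a labeling satisfies.

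\begin{proposition}[\cite{almss,raz}, in the regular form of \cite{feige}]\label{prop:lc}
For every $\delta>0$, there are integers $q,r_0,L$ and a polynomial-time map from 3SAT formulas to Label Cover instances with $L$ labels, degree $q$ on $\mathcal U$ and degree $r_0$ on $\mathcal W$. Satisfiable formulas give value $1$, and unsatisfiable formulas give value at most $\delta$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 5.17]{meckes}}]\label{prop:conc}
Let $\bm\Theta$ be a finite tuple of independent random matrices, each uniform on one of the two connected components of $O(r)$. If $T$ is $\Lambda$-Lipschitz for the Frobenius norm of the tuple, then for all $x>0$,
\[
\Pr\big(T(\bm\Theta)\ge\E\,T(\bm\Theta)+x\big)\le\exp\big(-(r-2)x^2/(24\Lambda^2)\big).
\]
\end{proposition}

We also use that rational matrices are dense in $O(r)$. This holds because every orthogonal matrix is a product of reflections, and a reflection with a rational normal vector is rational.

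\subsection{The Construction}
Take an instance as in Proposition \ref{prop:lc} and an integer $s$, which will be a large constant. Set
\[
r=r_0s,\qquad k=s|\mathcal E|=qs|\mathcal U|=r|\mathcal W|.
\]
Fix an ordering of the neighbors of each vertex, and let $w_1(u),\dots,w_q(u)$ be the neighbors of $u\in\mathcal U$. Fix also a rational $\bm H\in O(q)$ with $H_{ji}^2\le3/q$ for all $i,j$. It is obtained by approximating the Hartley matrix, whose entries are $(\cos(2\pi ij/q)+\sin(2\pi ij/q))/\sqrt q$.

Split the coordinates of $\mathbb R^k$ into blocks of size $r$, one for each $w\in\mathcal W$. For each $w$ and each label $b\in[L]$, choose a matrix $\bm O_{w,b}\in O(r)$. We view its columns as an orthonormal basis of block $w$ and denote them by $\bm o_{w,b,u,p}$, where $u$ is a neighbor of $w$ and $p\in[s]$. The columns of $\bm V$ are
\begin{align}\label{eqn:vectors}
\bm v_{u,p,\ell,i}=\sum_{j=1}^qH_{ji}\ \bm o_{w_j(u),\,\pi_{uw_j(u)}(\ell),\,u,\,p}\qquad(u\in\mathcal U,\ p\in[s],\ \ell\in[L],\ i\in[q]).
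\end{align}
The summands lie in different blocks, so these are unit vectors. There are $n=kL$ of them.

Write \eqref{eqn:vectors} as $\bm V=\bm O\bm M$, where $\bm O$ has the columns $\bm o_{w,b,u,p}$ and $\bm M$ holds the coefficients $H_{ji}$. We have $\bm O\bm O^\top=L\I$. For each fixed $\ell$, the columns of $\bm M$ are orthonormal, so $\bm M\bm M^\top\preceq L\I$. Consequently,
\begin{align}\label{eqn:norms}
\|\bm M\|\le\sqrt L,\qquad\|\bm V\|\le L.
\end{align}

\begin{lemma}\label{lem:yes}
If the instance has value $1$, then for every choice of the matrices $\bm O_{w,b}$, some $k$ columns of $\bm V$ are orthonormal.
\end{lemma}
\begin{proof}
Let $\sigma$ satisfy every edge. The $k$ vectors $\bm o_{w,\sigma(w),u,p}$ form an orthonormal basis of $\mathbb R^k$. Group them by $(u,p)$. Applying the orthogonal matrix $\bm H$ within each group produces the $k$ columns $\bm v_{u,p,\sigma(u),i}$.
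\end{proof}

\subsection{The Expected Determinant}
We begin with a single block. The next lemma shows that, to beat random directions, one must take many columns from the same basis.

\begin{lemma}\label{lem:block}
Let $\bm O_1,\dots,\bm O_L$ be independent and Haar distributed on $O(r)$. Let $\bm Q$ consist of $j_b$ prescribed columns of $\bm O_b$ for each $b$, and let $j=\sum_bj_b$. Then for every $t\in(0,1]$,
\[
\E\det(\bm Q^\top\bm Q)\le\ee\sqrt r\ \ee^{rc(t)}\,t^j\sum_{b=1}^L\ee^{j_b}.
\]
\end{lemma}
\begin{proof}
We may assume $j\le r$, since otherwise the determinant vanishes. Let $\bm G=[\bm G_1,\dots,\bm G_L]$ be a standard Gaussian $r\times j$ matrix, where $\bm G_b$ has $j_b$ columns. The polar factor of $\bm G_b$ is distributed as $j_b$ columns of a Haar matrix and is independent of $\bm G_b^\top\bm G_b$. We may therefore let $\bm Q$ consist of these polar factors. Then
\[
\det(\bm G^\top\bm G)=\det(\bm Q^\top\bm Q)\prod_b\det(\bm G_b^\top\bm G_b),
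\]
with independent factors on the right. The Cauchy--Binet formula gives $\E\det(\bm G^\top\bm G)=\binom rj j!=(r)_j$, and likewise for each $\bm G_b$. Hence
\[
\E\det(\bm Q^\top\bm Q)=(r)_j\Big/\prod_b(r)_{j_b}.
\]
For the numerator, $r!\le\ee\sqrt r\,(r/\ee)^r$ yields
\[
\frac{(r)_j}{(rt)^j}=\frac{r!}{(rt)^r}\cdot\frac{(rt)^{r-j}}{(r-j)!}\le\frac{r!\,\ee^{rt}}{(rt)^r}\le\ee\sqrt r\ \ee^{rc(t)}.
\]
For the denominator, put $x=j_b/r$. Then
\[
\log\frac{(r)_{j_b}}{r^{j_b}}\ge r\int_0^x\log(1-y)\,dy=r\big(-x-(1-x)\log(1-x)\big)\ge-rx^2=-\frac{j_b^2}{r}.
\]
Finally, $j\le r$ implies $\exp(\sum_bj_b^2/r)\le\exp(\max_bj_b)\le\sum_b\ee^{j_b}$.
\end{proof}

When we multiply this bound over all blocks, the sums over $b$ become a sum over labelings of $\mathcal W$. This is how the value of the instance enters. Write $F_S=\log\det(\I+a\bm V_S^\top\bm V_S)$, and let $\overline F_S$ be its expectation when all the $\bm O_{w,b}$ are independent and Haar distributed.

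\begin{lemma}\label{lem:no}
If the instance has value at most $\delta$, then every $S$ with $|S|=k$ satisfies
\[
\overline F_S\le k\Big(\phi(a)+\sqrt{6a\delta}+\frac{\log(\ee L\sqrt r)}{r}\Big).
\]
\end{lemma}
\begin{proof}
Let $t$ attain the minimum in \eqref{eqn:phi}. Set $\bm A=\bm O^\top\bm O$ and $\bm B=\bm M_S\bm M_S^\top$. Both are indexed by the tuples $(w,b,u,p)$, and $\bm B$ is deterministic. By the Cauchy--Binet formula,
\[
\ee^{F_S}=\det(\I+a\bm A\bm B)=\sum_{|J|=|J'|}a^{|J|}\det\bm A_{J,J'}\det\bm B_{J',J}.
\]
Negating one column of $\bm O$ preserves its distribution. If that column lies in exactly one of $J$ and $J'$, this negates $\det\bm A_{J,J'}$. So only the terms with $J=J'$ survive in expectation.

The matrix $\bm A_{J,J}$ is block diagonal, with one independent block for each $w$. For $\sigma:\mathcal W\to[L]$, let $\Omega_\sigma$ be the set of tuples $(w,b,u,p)$ with $b=\sigma(w)$. Applying Lemma \ref{lem:block} to each block and expanding the product gives
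\[
\E\det\bm A_{J,J}\le\kappa\,t^{|J|}\sum_\sigma\ee^{|J\cap\Omega_\sigma|},\qquad\kappa:=(\ee\sqrt r)^{|\mathcal W|}\,\ee^{kc(t)}.
\]
Let $\bm\Pi_\sigma$ be the coordinate projection onto $\Omega_\sigma$. Since $\det\bm B_{J,J}\ge0$, we obtain
\begin{align}
\E\,\ee^{F_S}&\le\kappa\sum_\sigma\sum_J(at)^{|J|}\ee^{|J\cap\Omega_\sigma|}\det\bm B_{J,J}\notag\\
&=\kappa\sum_\sigma\det\Big(\I+at\,\bm M_S^\top\big(\I+(\ee-1)\bm\Pi_\sigma\big)\bm M_S\Big)\notag\\
&\le\kappa\,(1+at)^k\sum_\sigma\det\big(\I+2a\,\bm M_S^\top\bm\Pi_\sigma\bm M_S\big).\label{eqn:sum}
\end{align}
The last step uses \eqref{eqn:subadd} and $(\ee-1)t\le2$, together with \eqref{eqn:rank} for the $k$ unit columns of $\bm M_S$.

Fix $\sigma$. For $u\in\mathcal U$, let $\rho_u$ be the largest fraction of the edges at $u$ that one label of $u$ satisfies together with $\sigma$. Giving each $u$ its best label shows that $\sum_uq\rho_u\le\delta|\mathcal E|$, and hence $\sum_{u,p}q\rho_u\le\delta k$. Let $n_{u,p}$ count the elements of $S$ whose first two indices are $(u,p)$, so that $\sum_{u,p}n_{u,p}=k$.

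Columns of $\bm M$ with different $(u,p)$ have disjoint supports, so $\bm M_S^\top\bm\Pi_\sigma\bm M_S$ is block diagonal over $(u,p)$. The block of $(u,p)$ has rank at most $q$, because exactly $q$ tuples of $\Omega_\sigma$ end in $(u,p)$. Its trace is at most $3\rho_un_{u,p}$, because each of its diagonal entries is a sum of at most $q\rho_u$ numbers $H_{ji}^2\le 3/q$. By \eqref{eqn:rank} and the Cauchy--Schwarz inequality,
\[
\log\det\big(\I+2a\,\bm M_S^\top\bm\Pi_\sigma\bm M_S\big)\le\sum_{u,p}\sqrt{6a\,q\rho_u\,n_{u,p}}\le k\sqrt{6a\delta}.
\]
Substitute this into \eqref{eqn:sum}. There are $L^{|\mathcal W|}$ labelings, and $|\mathcal W|=k/r$. The claim follows from $\overline F_S\le\log\E\,\ee^{F_S}$.
\end{proof}

\subsection{From Random Bases to a Fixed Table}
Lemma \ref{lem:no} concerns one set $S$, whereas we need a single choice of bases that works for all sets. Up to a small error, $F_S$ is a sum of local terms. These terms come in only $\ee^{O(s)}$ forms, and each exceeds its mean noticeably with probability $\ee^{-\Omega(s^2)}$. A table of constant size therefore serves all instances.

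\begin{lemma}\label{lem:table}
Fix $a,\eta>0$, the integers $q,r_0,L$, and $\bm H$. For every sufficiently large constant $s$, there is a deterministic polynomial-time algorithm that, given an instance with these parameters, outputs rational matrices $\bm O_{w,b}\in O(r)$ such that
\[
F_S\le\overline F_S+3\eta k\qquad\text{for all }S\text{ with }|S|=k.
\]
\end{lemma}
\begin{proof}
In this proof, the constants $\Delta,N,C_1,C_2$ depend neither on $s$ nor on the instance.

\emph{Step 1: local terms.} Choose a polynomial $\psi$, of some degree $\Delta$, with $|\psi(x)-\log(1+ax)|\le\eta$ on $[0,L^2]$. Let $T_{u,S}$ be the sum of those diagonal entries of $\psi(\bm V_S^\top\bm V_S)$ that belong to columns with first index $u$. By \eqref{eqn:norms}, for every choice of bases,
\begin{align}\label{eqn:local}
\Big|F_S-\sum_{u\in\mathcal U}T_{u,S}\Big|\le\eta k.
\end{align}
Two columns of $\bm V$ are orthogonal unless their vertices in $\mathcal U$ are within distance two. Hence $T_{u,S}$ is unchanged if we delete from $S$ all columns whose vertex is farther than $2\Delta$ from $u$. It thus involves only the matrices $\bm O_{w,b}$ with $w$ in the ball of radius $2\Delta+1$ around $u$.

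\emph{Step 2: a table.} Let $N$ bound the number of vertices in any ball of radius $4\Delta+2$. Greedily compute a coloring $\chi:\mathcal W\to[N]$ in which distinct vertices within distance $4\Delta+2$ receive distinct colors. Given a table $\bm\Theta=(\bm\Theta_{h,b})\in O(r)^{N\times L}$, put $\bm O_{w,b}=\bm\Theta_{\chi(w),b}$.

Each $T_{u,S}$ is now a function of $\bm\Theta$, determined by two pieces of data. The first is the rooted ball of radius $2\Delta+1$ around $u$, with its colors, its edge maps, and the position of each edge in the orderings at its endpoints. There are at most $C_1$ possibilities for it. The second is the part of $S$ in that ball, for which there are at most $2^{NLqs}$ possibilities. So, over all instances, vertices $u$ and sets $S$, these functions form a family $\mathcal T$ of size at most $C_12^{NLqs}$.

Every $T\in\mathcal T$ is $C_2\sqrt s$-Lipschitz. To see this, let $\bm W$ and $\bm W'$ be the matrices of columns retained in Step 1, under tables $\bm\Theta$ and $\bm\Theta'$. No color repeats in the ball, so \eqref{eqn:norms} gives $\|\bm W-\bm W'\|_F\le\sqrt L\,\|\bm\Theta-\bm\Theta'\|_F$. Telescoping gives
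\[
\big\|(\bm W^\top\bm W)^j-(\bm W'^\top\bm W')^j\big\|_F\le2jL^{2j-1}\|\bm W-\bm W'\|_F .
\]
Since $T$ is a sum of at most $Lqs$ diagonal entries, the claim follows from the Cauchy--Schwarz inequality.

\emph{Step 3: a good table exists.} Draw the $NL$ matrices of $\bm\Theta$ independently from the Haar measure, and condition on the signs of their determinants. Negating a first column moves a matrix by $2$ in Frobenius norm and exchanges the uniform measures on the two components of $O(r)$. So each conditional mean of $T$ is within $2C_2\sqrt{NLs}$ of $\E\,T$. For large $s$, this is at most $\eta s/2$, and Proposition \ref{prop:conc} gives
\[
\Pr\big(T\ge\E\,T+\eta s\ \text{ for some }T\in\mathcal T\big)\le C_12^{NLqs}\exp\Big(-\frac{(r_0s-2)\,\eta^2s}{96\,C_2^2}\Big).
\]
The right side is less than one for large $s$. The tables with $T<\E\,T+\eta s$ for all $T\in\mathcal T$ then form a nonempty open set, which contains a rational table. This table does not depend on the instance, so we build it into the algorithm.

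\emph{Step 4: summing up.} No color repeats in the ball around $u$. The mean of $T_{u,S}$ under a random table therefore equals its mean under fully independent bases. Using \eqref{eqn:local} twice and $s|\mathcal U|\le k$, we conclude that
\[
F_S\le\eta k+\sum_u\big(\E\,T_{u,S}+\eta s\big)\le\overline F_S+3\eta k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $\eta=\varepsilon/5$, and apply Proposition \ref{prop:lc} with $\delta=\eta^2/(6a)$. Choose a constant $s\ge k_0$ so large that Lemma \ref{lem:table} applies and $\log(\ee L\sqrt r)\le\eta r$. Output the vectors \eqref{eqn:vectors}, with the bases from Lemma \ref{lem:table}. Part (a) is Lemma \ref{lem:yes}. Part (b) follows from Lemmas \ref{lem:no} and \ref{lem:table}.
\end{proof}

\section{Examples and Their Approximation Thresholds}\label{sec:examples}
We now apply Theorem \ref{thm:hard} with a moderate value of $a$ to obtain the threshold for information gain, and with a large value of $a$ to obtain the remaining thresholds.

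\subsection{Information Gain}
\begin{corollary}\label{cor:info}
For every $\varepsilon>0$, approximating Problem \eqref{prob:main} with ratio $\alpha+\varepsilon$ is NP-hard.
\end{corollary}
\begin{proof}
By continuity, there are a rational $a>0$ and some $\varepsilon'>0$ with $\phi(a)+\varepsilon'<(\alpha+\varepsilon)\log(1+a)$. Apply Theorem \ref{thm:hard} with $a$ and $\varepsilon'$, and let $\bm K=a\bm V^\top\bm V$. Then $\OPT\ge k\log(1+a)$ in case (a), whereas $\OPT\le k(\phi(a)+\varepsilon')$ in case (b).
\end{proof}

\begin{remark}
The reduction also applies to estimating the optimal value. Unless $\mathrm P=\mathrm{NP}$, no upper bound computable in polynomial time has a better worst-case ratio than \eqref{prob:relax} as $k\to\infty$.
\end{remark}

\subsection{Principal Minors, Simplices and D-Optimal Design}
\begin{corollary}\label{cor:det}
For every $\varepsilon\in(0,1/2)$, it is NP-hard to approximate:
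\begin{enumerate}
\item[(a)] the largest $k\times k$ principal minor of a positive semidefinite matrix within a factor $\ee^{(1-\varepsilon)k}$, even when its rank is at most $k$;
\item[(b)] the volume of the largest simplex in the convex hull of given points of $\mathbb Q^k$ within a factor $\ee^{(1/2-\varepsilon)k}$;
\item[(c)] the D-optimal design value $\max_{|S|=k}\det(\sum_{i\in S}\bm v_i\bm v_i^\top)^{1/d}$, where $\bm v_i\in\mathbb Q^d$, within a factor $\ee^{1-\varepsilon}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $a\ge1$, taking $t=a^{-1/2}$ in \eqref{eqn:phi} gives
\[
\phi(a)-\log a\le\log(1+a^{-1/2})+a^{-1/2}-1\le-1+2/\sqrt a.
\]
Apply Theorem \ref{thm:hard} with $a=36/\varepsilon^2$ and accuracy $\varepsilon/3$. If the formula is satisfiable, then $\det(\bm V_S)^2=1$ for some $S$. Otherwise, every $S$ of size $k$ satisfies
\[
\det(\bm V_S)^2\le a^{-k}\det(\I+a\bm V_S^\top\bm V_S)<\ee^{-(1-\varepsilon)k}.
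\]
This proves (a), with the matrix $\bm V^\top\bm V$, and (c), with $d=k$.

For (b), take the origin and the columns of $\bm V$ as the points. In the satisfiable case, some simplex has volume $1/k!$. Volume is convex in each vertex, so a largest simplex can always be chosen with its vertices among the points. The volume of a simplex is $1/k!$ times the absolute determinant of its vertex matrix with a row of ones appended. In the unsatisfiable case, expanding along that row bounds the volume by $(k+1)\ee^{-(1-\varepsilon)k/2}/k!$. This is less than $\ee^{-(1/2-\varepsilon)k}/k!$ once $k_0$ is large.
\end{proof}

\section{Conclusion}
We determined the approximation threshold of maximum information gain and showed that the matrix perspective relaxation attains it. We also showed that the known guarantees for the largest principal minor, the largest simplex and D-optimal design are optimal up to lower-order terms. The function $c(t)$ controls both sides. It is the entropy gained by reweighting in the algorithm, and it measures the volume lost to random directions in the reduction.

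Three questions remain: (1) whether the ratio $\alpha$ is achievable under matroid constraints, (2) whether the factor $1+2/\sqrt k$ in Theorem \ref{thm:round} can be removed, and (3) whether the reduction gives sharp bounds for other spectral criteria, such as A-optimal design.

\appendix
\section{Omitted Proofs}\label{app:alpha}
\begin{proof}[Proof of Proposition \ref{prop:alpha}]
The derivative of $\log(1+at)+c(t)$ with respect to $t$ is $1-1/(t+at^2)$, which is increasing. The minimizer in \eqref{eqn:phi} therefore satisfies $a=(1-t)/t^2$. This relation is a bijection between $a>0$ and $t\in(0,1)$, and under it
\[
\phi(a)=\xi(t):=t-1-2\log t,\qquad\log(1+a)=\zeta(t):=\log(1-t+t^2)-2\log t.
\]
This proves the formula for $\alpha$.

Next, $\zeta'(t)=(t-2)/(t(1-t+t^2))<0$ and $\xi'(t)=(1-t+t^2)\zeta'(t)$. With $\beta=0.7861$, it follows that
\[
(\xi-\beta\zeta)'(t)=(t-0.31)(t-0.69)\,\zeta'(t).
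\]
So $\xi-\beta\zeta$ attains its minimum over $(0,1]$ at $t=0.31$ or at $t=1$, where it vanishes. To five decimals, $\xi(0.31)=1.65237$ and $\zeta(0.31)=2.10169$, whence $0.7861<\xi(0.31)/\zeta(0.31)<0.7863$. The first inequality shows that $\xi\ge\beta\zeta$ on $(0,1]$, so $\alpha\ge0.7861$. The second gives $\alpha\le0.7863$.
\end{proof}

\end{document}
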